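\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\hZ}{\widehat Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\bf The Sharp Sobolev Constant of a Compact Sub-Riemannian Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a compact equiregular sub-Riemannian manifold with a smooth volume and homogeneous dimension $Q\ge3$. Let $K$ be the supremum of the sharp Folland--Stein constants of its tangent groups, and let $Q^*=2Q/(Q-2)$. We prove that $K$ is the first best Sobolev constant of $M$ and that it is attained:
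\[
\|u\|_{L^{Q^*}(M)}\le K\|\nabla_Hu\|_{L^2(M)}+A\|u\|_{L^2(M)}.
\]
The step is arbitrary and the tangent group may vary from point to point. If the tangent groups are of Heisenberg type and $\dim M>3$, the inequality also holds with every term squared. This proves the analogue of Aubin's conjecture on contact Riemannian and quaternionic contact manifolds, with no integrability assumption.
\end{abstract}

{\noindent\small\bf Key words:} Sharp Sobolev inequality, sub-Riemannian manifolds, Carnot groups, subelliptic estimates.

{\noindent\small\bf Mathematics Subject Classification (2020)}\quad 53C17 $\cdot$ 46E35 $\cdot$ 35H20

\section{Introduction}

For $N\ge3$ and $2^*=2N/(N-2)$, the best constant $S_N$ in the inequality
\[
\|u\|_{L^{2^*}(\R^N)}\le S_N\|\nabla u\|_{L^2(\R^N)}
\]
was found by Aubin \cite{A} and Talenti \cite{T}. Equality holds exactly for the multiples, translates and dilates of $(1+|x|^2)^{-(N-2)/2}$.

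On a compact Riemannian manifold a lower-order term is needed. Aubin conjectured that this term absorbs the whole effect of the geometry, that is,
\begin{equation}\label{aubin}
\|u\|_{L^{2^*}(M)}^2\le S_N^2\|\nabla u\|_{L^2(M)}^2+A\|u\|_{L^2(M)}^2 .
\end{equation}
Hebey and Vaugon \cite{HV} proved this. Druet \cite{D} and Aubin--Li \cite{AL} treated other exponents, and Li--Ricciardi \cite{LR} refined the remainder. These results belong to the $AB$ program \cite{H,DH}, whose first two questions are to find the infimum of the admissible coefficients of the gradient, and to decide whether it is itself admissible. The questions are asked both for \eqref{aubin} and for the weaker inequality without squares. Recent work includes \cite{MNQ}, on the latter form for noncompact manifolds, and \cite{FJWX}, on moment constraints.

In sub-Riemannian geometry the models are the Carnot groups. On each of them with $Q\ge3$ the Folland--Stein inequality holds \cite{F} and has extremals \cite{GV,V}. The sharp constant was computed for the Heisenberg group by Jerison--Lee \cite{JL88}, with another proof by Frank--Lieb \cite{FL}. It was computed for the quaternionic Heisenberg group by Ivanov--Minchev--Vassilev \cite{IMV}, and for all groups of Heisenberg type by Yang \cite{Yang}. For a general Carnot group neither the constant nor the extremals are known.

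Much less is known on curved spaces. On compact CR manifolds, inequalities with an $\varepsilon$ loss in the constant are due to Shi (see the account in \cite{TZ}) and Yan \cite{Yan}. Tang and Zhang \cite{TZ} recently removed the loss and proved the CR analogue of \eqref{aubin}. The Yamabe problem has been studied on quaternionic contact manifolds \cite{W} and on contact Riemannian manifolds \cite{WW}. On general equiregular manifolds, Frank and Helffer \cite{FH} proved an asymptotically sharp Faber--Krahn inequality. To our knowledge, a Sobolev inequality with the exact constant was available only in the Riemannian and CR cases, and on manifolds locally isometric to a Carnot group, where a partition of unity suffices.

We answer both questions on every compact equiregular manifold. Let $H\subset TM$ be a distribution with a metric $g$, and let $v$ be a smooth positive volume. Put $H^1=H$ and $H^{j+1}=H^j+[H,H^j]$. The structure is \emph{equiregular} of step $s$ if all $H^j$ are subbundles and $s$ is the first index with $H^s=TM$. Its homogeneous dimension is $Q=\sum_jj\operatorname{rank}(H^j/H^{j-1})$. The tangent group $G_x$ is the Carnot group with Lie algebra $\bigoplus_jH^j_x/H_x^{j-1}$. It inherits a horizontal metric from $g$ and a Haar measure $dv_x$ from $v$. Let $K(x)$ be the best constant in
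\begin{equation}\label{model}
\|f\|_{L^{Q^*}(G_x)}\le K(x)\|\hn f\|_{L^2(G_x)},\qquad Q^*=\frac{2Q}{Q-2},
\end{equation}
where $\hn$ is the horizontal gradient of $G_x$, and set $K=\sup_{x\in M}K(x)$.

\begin{thm}\label{thm1}
Let $(M,H,g,v)$ be a compact connected equiregular sub-Riemannian manifold without boundary, with $Q\ge3$. Then $K<\infty$, and there is $A>0$ such that
\[
\|u\|_{L^{Q^*}(M)}\le K\|\nabla_Hu\|_{L^2(M)}+A\|u\|_{L^2(M)},\qquad u\in S^{1,2}(M).
\]
No such inequality holds with a constant smaller than $K$.
\end{thm}

We say that $(M,H,g)$ is \emph{of Heisenberg type} if it has step two and, for every one-form $\theta$ annihilating $H$, the skew-symmetric endomorphism of $H$ representing $d\theta|_H$ is at each point a multiple of an orthogonal complex structure. Equivalently, every $G_x$ is a group of Heisenberg type. Examples are contact Riemannian manifolds, whether or not the almost CR structure is integrable, quaternionic contact manifolds of every dimension, and the $H$-type foliations of \cite{BGRV}.

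\begin{thm}\label{thm2}
Assume in addition that $(M,H,g)$ is of Heisenberg type and that $\dim M>3$. Then there is $A>0$ such that
\[
\|u\|_{L^{Q^*}(M)}^2\le K^2\|\nabla_Hu\|_{L^2(M)}^2+A\|u\|_{L^2(M)}^2,\qquad u\in S^{1,2}(M).
\]
\end{thm}

In dimension three a structure of Heisenberg type is locally CR, which is the setting of \cite{TZ}. We do not decide whether the squared inequality holds on every equiregular manifold. Our proof of it uses uniqueness and nondegeneracy of the extremals on the tangent group, whereas Theorem~\ref{thm1} uses no information about extremals.

The proofs develop the main idea of Tang and Zhang \cite{TZ}. One takes a minimizer below the sharp threshold, cuts it off, moves it to the model group, and applies the sharp inequality there. The error terms contain non-horizontal derivatives, and these are controlled by subelliptic estimates because the minimizer solves an equation.

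Two obstacles appear outside the CR case. First, there is no explicit bubble, and derivatives of every weight up to $s$ occur. We obtain a pointwise bound of the kind used by Druet \cite{D} directly from the second variation, a tool suggested by \cite{FL}, and deduce all the derivative estimates from it. Second, the CR normal coordinates of \cite{JL89} agree with the model up to errors of order two, while in general there is an error of order one. For Theorem~\ref{thm2} we show that this error vanishes on the extremals. The proof combines Theorem~\ref{thm1} with a parity property familiar from heat kernel expansions \cite{CHT}. What remains is absorbed by a stability inequality; see \cite{LR,FJWX} for related uses of nondegeneracy and stability.

Section~\ref{s2} collects the local theory. Section~\ref{s3} introduces the minimizers, and Section~\ref{s4} proves the pointwise bound and its consequences. Theorems~\ref{thm1} and~\ref{thm2} are proved in Sections~\ref{s5} and~\ref{s6}. The appendix proves the stability inequality on all groups of Heisenberg type.

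\section{Preliminaries}\label{s2}

We write $N=\dim M$, $m=\operatorname{rank}H$, $q=Q^*$ and $\|\cdot\|_r=\|\cdot\|_{L^r(M,dv)}$. Functions are real valued. Unless stated otherwise, the positive constants $c,C$ depend only on $(M,H,g,v)$. The space $S^{1,2}(M)$ is the completion of $C^\infty(M)$ for the norm $\|\nabla_Hu\|_2+\|u\|_2$, and $\Delta_H=\dv_v\nabla_H$. The Carnot--Carath\'eodory distance is $d$, and its balls are $B(x,t)$. A $d$-Lipschitz function $\phi$ belongs to $S^{1,2}(M)$, with $|\nabla_H\phi|\le\operatorname{Lip}\phi$ \cite{GN}.

A local frame $Z_1,\dots,Z_N$ with weights $1=n_1\le\dots\le n_N=s$ is \emph{adapted} if $\{Z_i:n_i\le j\}$ spans $H^j$ for each $j$ and $Z_1,\dots,Z_m$ are orthonormal. We fix finitely many adapted frames, and compact subsets of their domains which cover $M$. At a point $x$ we use a frame whose compact set contains $x$. Set
\[
\Psi_x(\xi)=\exp\Big(\sum_i\xi_iZ_i\Big)(x),\quad \delta_t\xi=(t^{n_i}\xi_i)_i,\quad \rho(\xi)=\max_i|\xi_i|^{1/n_i},\quad \Omega_t=\{\rho<t\}.
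\]
The frame identifies $G_x$, in exponential coordinates, with $\R^N$. Then $dv_x=v(Z_1,\dots,Z_N)(x)\,d\xi$, and $\delta_t$ is an automorphism for every $t\ne0$. Let $\hZ_i$ be the corresponding left-invariant fields, so that $\hn f=(\hZ_1f,\dots,\hZ_mf)$. The letter $I$ denotes a word in $\{1,\dots,N\}$ of length $0$, $1$ or $2$. We write $Z_I$, $\hZ_I$ for the corresponding products of fields, and $|I|$ for the sum of their weights.

We use five standard facts, all uniform in the base point.

\medskip\noindent
(P1) \emph{Ball-box theorem} \cite{NSW,Be}. There is $r_0\in(0,1/4)$ such that $\Psi_x$ is a diffeomorphism on $\Omega_{4r_0}$, its image has volume at most $1$, and
\[
B(x,ct)\subset\Psi_x(\Omega_t)\subset B(x,Ct),\qquad t\le4r_0 .
\]
Moreover $ct^Q\le v(B(x,t))\le Ct^Q$ for $t\le\operatorname{diam}M$.

\medskip\noindent
(P2) \emph{Nilpotent approximation} \cite{RS,Be,CP}. The frames $Z_i^{x,t}=t^{n_i}(\Psi_x\circ\delta_t)^*Z_i$ on $\Omega_2$, $0<t\le 2r_0$, extend smoothly in $(x,t,\xi)$ to $t=0$, and $Z_i^{x,0}=\hZ_i$.

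\medskip\noindent
(P3) \emph{Sobolev embedding} \cite{CDG,GN96}. One has $\|u\|_q^2\le C_S(\|\nabla_Hu\|_2^2+\|u\|_2^2)$, and $S^{1,2}(M)$ embeds compactly in $L^r(M)$ for $r<q$.

\medskip\noindent
(P4) \emph{Moser's estimates} \cite{CDG,CGL}. Weak solutions of $\Delta_Hu=Pu$ with $P\in L^p$, $p>Q/2$, are bounded and continuous. There is $t_*\in(0,1]$ such that the following holds for continuous $u\ge0$, $t\le t_*$ and $L>0$. If $-\Delta_Hu\le Lt^{-2}u$ in $B(y,t)$, then
\[
u(y)^2\le C_Lt^{-Q}\int_{B(y,t)}u^2\,dv .
\]
If $|\Delta_Hu|\le Lt^{-2}u$ in $B(y,2t)$, then $\sup_{B(y,t)}u\le C_L\inf_{B(y,t)}u$.

\medskip\noindent
(P5) \emph{Subelliptic estimates} \cite{Ho,CHT}. By (P2), the operators $\Delta^{x,t}=t^2(\Psi_x\circ\delta_t)^*\Delta_H$ belong to a compact smooth family of H\"ormander operators on $\Omega_2$. Hence there is $\epsilon_0>0$ such that, for $\alpha\ge0$ and $\chi,\chi'\in C_c^\infty(\Omega_2)$ with $\chi'=1$ near $\operatorname{supp}\chi$,
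\[
\|\chi f\|_{H^{\alpha+\epsilon_0}}\le C_{\alpha,\chi,\chi'}\big(\|\chi'\Delta^{x,t}f\|_{H^\alpha}+\|\chi'f\|_{L^2}\big).
\]
Here $H^\alpha$ is the Euclidean Sobolev space.

\medskip
From now on we identify $\Omega_{4r_0}$ with its image under $\Psi_x$. Applying (P2) with $t=\rho(\xi)$ gives
\begin{equation}\label{equiv}
c\sum_I\rho^{|I|}|Z_If|\le\sum_I\rho^{|I|}|\hZ_If|\le C\sum_I\rho^{|I|}|Z_If|\quad\text{on }\Omega_{2r_0}.
\end{equation}
For $j\le m$ write $Z_j=\hZ_j+\sum_ia_{ji}\hZ_i$. Then
\[
Z_j^{x,t}=\hZ_j+\sum_it^{1-n_i}(a_{ji}\circ\delta_t)\hZ_i ,
\]
so (P2) shows that $a_{ji}=O(\rho^{n_i})$. By Taylor's formula,
\begin{equation}\label{taylor}
a_{ji}=p_{ji}+O(\rho^{n_i+1}),\qquad dv=\big(1+b+O(\rho^2)\big)\,dv_x ,
\end{equation}
where $p_{ji}$ and $b$ are $\delta_t$-homogeneous polynomials of degrees $n_i$ and $1$, with coefficients bounded uniformly in $x$. Put $Y_j=\sum_ip_{ji}\hZ_i$, and for functions on $G_x$ define
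\[
\cA_x(f)=\int\Big(2\sum_{j\le m}\hZ_jf\,Y_jf+b|\hn f|^2\Big)dv_x,\qquad
\cN(f)^2=\sum_I\int\rho^{2|I|}|\hZ_If|^2\,dv_x .
\]
Under the scaling $f\mapsto t^{-(Q-2)/2}f\circ\delta_{1/t}$, both $\cA_x$ and $\cN$ are multiplied by $t$.

\begin{lemma}\label{expand}
For $f\in C_c^\infty(\Omega_{2r_0})$ we have $|\cA_x(f)|\le C\|\hn f\|_{L^2(G_x)}\cN(f)$, and
\begin{align*}
\int_M|\nabla_Hf|^2\,dv&=\int|\hn f|^2\,dv_x+\cA_x(f)+O\big(\cN(f)^2\big),\\
\int_M|f|^q\,dv&=\int(1+b)|f|^q\,dv_x+O\Big(\int\rho^2|f|^q\,dv_x\Big).
\end{align*}
\end{lemma}

\begin{proof}
Let $E=\sum_i\rho^{n_i}|\hZ_if|$. Then $|Y_jf|+\rho|\hn f|\le CE$, which gives the bound on $\cA_x$. By \eqref{taylor}, $Z_jf=\hZ_jf+Y_jf+O(\rho E)$. Square this and multiply by $1+b+O(\rho^2)$. Every term other than $|\hn f|^2$ and the integrand of $\cA_x$ is $O(E^2)$. The last formula follows directly from \eqref{taylor}.
\end{proof}

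Given $f\in C_c^\infty(G_x)$, apply the lemma to $f_t=t^{-(Q-2)/2}f\circ\delta_{1/t}$. As $t\to0$,
\[
\|f_t\|_q\to\|f\|_{L^q(G_x)},\qquad\|\nabla_Hf_t\|_2\to\|\hn f\|_{L^2(G_x)},\qquad\|f_t\|_2\to0 .
\]
Thus every admissible coefficient of the gradient is at least $K(x)$. This proves the last assertion of Theorem~\ref{thm1}. With (P3) it also gives $K^2\le C_S$. We write $S=K^{-2}$.

\section{Some estimates for the minimizers}\label{s3}

For $\ell\ge1$ let
\[
\lambda_\ell=\inf_{u\ne0}\frac{\|\nabla_Hu\|_2^2+\ell\|u\|_2^2}{\|u\|_q^2}.
\]
Throughout Sections~\ref{s3} and~\ref{s4} we assume that $\ell$ is large and that $\lambda_\ell<\gamma$ for some $\gamma\le S$. Since $\|u\|_r\to\|u\|_q$ as $r\to q$ for each fixed $u$, there is an exponent $r$ with $(2+q)/2\le r<q$ such that
\[
\lambda:=\inf_{u\ne0}\frac{\|\nabla_Hu\|_2^2+\ell\|u\|_2^2}{\|u\|_r^2}<\gamma .
\]
All constants below are independent of $\ell$, $\gamma$ and $r$.

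\begin{proposition}
The infimum $\lambda$ is attained by a smooth function $u>0$ with $\|u\|_r=1$ and
\begin{equation}\label{EL}
-\Delta_Hu+\ell u=Vu,\qquad V:=\lambda u^{r-2}.
\end{equation}
Moreover $c\le\lambda\le S$ and $\|u\|_q\le C$. For every Lipschitz function $\psi$,
\begin{equation}\label{IMS}
\int_M\big(|\nabla_H(\psi u)|^2+\ell\psi^2u^2\big)dv=\int_M\big(V\psi^2+|\nabla_H\psi|^2\big)u^2\,dv .
\end{equation}
\end{proposition}

\begin{proof}
The compact embedding gives a minimizer $u\ge0$, which solves \eqref{EL} weakly. Since $r<q$, we have $V\in L^p$ for some $p>Q/2$. By (P4), $u$ is continuous and positive, and then it is smooth by subelliptic regularity. By H\"older's inequality and (P3), $c\le\|u\|_q^2\le C_S\lambda$, which gives the bounds. Testing \eqref{EL} with $\psi^2u$ gives \eqref{IMS}.
\end{proof}

Let $d\nu=u^r\,dv$, a probability measure. Minimality yields a Poincar\'e inequality for $\nu$.

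\begin{lemma}\label{poinc}
For every Lipschitz function $\phi$,
\[
\frac{(r-2)\lambda}{2}\iint\big(\phi(y)-\phi(y')\big)^2\,d\nu(y)\,d\nu(y')\le\int_M|\nabla_H\phi|^2u^2\,dv .
\]
\end{lemma}

\begin{proof}
We may assume that $\int\phi\,d\nu=0$, so that the double integral equals $2\int\phi^2d\nu$. By \eqref{IMS}, the energy of $(1+t\phi)u$ is
\[
\lambda+t^2\lambda\int\phi^2\,d\nu+t^2\int_M|\nabla_H\phi|^2u^2\,dv .
\]
It is at least
\[
\lambda\|(1+t\phi)u\|_r^2=\lambda+t^2(r-1)\lambda\int\phi^2\,d\nu+o(t^2).
\]
Comparing the coefficients of $t^2$ proves the lemma.
\end{proof}

Set $\vartheta=\frac{2r}{r-2}-Q=\frac{(Q-2)(q-r)}{r-2}>0$.

\begin{lemma}\label{mass}
Let $y\in M$ and $t=V(y)^{-1/2}$. If $t\le t_*$ and $V\le4V(y)$ on $B(y,t)$, then
\[
\nu(B(y,t))\ge ct^{-\vartheta}\ge c .
\]
\end{lemma}

\begin{proof}
We have $-\Delta_Hu\le4t^{-2}u$ in $B(y,t)$. By (P4) and H\"older's inequality, $u(y)^r\le Ct^{-Q}\nu(B(y,t))$. On the other hand, $u(y)^r=(\lambda t^2)^{-r/(r-2)}\ge ct^{-2r/(r-2)}$.
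\end{proof}

Let $x$ be a maximum point of $u$, and put $t_0=V(x)^{-1/2}$ and $d_x=d(x,\cdot)$. Since $\Delta_Hu(x)\le0$, we have $V(x)\ge\ell$, that is, $t_0\le\ell^{-1/2}$. So Lemma~\ref{mass} applies at $x$. As $\nu$ has total mass one, it also gives $t_0^{-\vartheta}\le C$. Since $u(x)^{q-r}\le Ct_0^{-2\vartheta/(Q-2)}$, we obtain
\begin{equation}\label{core}
\nu(B(x,t_0))\ge c,\qquad u^{q-r}\le C\quad\text{on }M .
\end{equation}

\section{A pointwise estimate}\label{s4}

\begin{proposition}\label{ptwise}
On $M$ we have $d_x^2\,V\le C$ and $d_x^2\,u^{q-2}\le C$.
\end{proposition}

\begin{proof}
Let $R^2=\max_Md_x^2V$, attained at $y$, and put $t=V(y)^{-1/2}=d_x(y)/R$. Note that $t\ge t_0$. We may assume that $R\ge4$ and $R\ge t_*^{-1}\operatorname{diam}M$, so that $t\le t_*$. On $B(y,t)$ we have $d_x\ge Rt/2$, and hence $V\le R^2/d_x^2\le4V(y)$. Lemma~\ref{mass} gives $\nu(B(y,t))\ge c$.

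Define $\phi=1$ where $d_x\le t$, $\phi=0$ where $d_x\ge Rt/2$, and
\[
\phi=1-\frac{\log(d_x/t)}{\log(R/2)}\quad\text{in between}.
\]Then $\phi=1$ on $B(x,t_0)$ and $\phi=0$ on $B(y,t)$, and both balls have $\nu$-measure at least $c$. By (P1), the integral of $d_x^{-Q}$ over $\{t<d_x<Rt/2\}$ is at most $C\log R$. Lemma~\ref{poinc} and H\"older's inequality now give
\[
c\le\int_M|\nabla_H\phi|^2u^2\,dv\le\|u\|_q^2\,\|\nabla_H\phi\|_Q^2\le C(\log R)^{\frac2Q-2}.
\]
Thus $R\le C$. The second estimate follows from the first and \eqref{core}.
\end{proof}

The first consequence is a decay estimate of Agmon type.

\begin{corollary}\label{agmon}
We have $\displaystyle\int_Me^{\sqrt\ell\,d_x}u^2\,dv\le C\int_Mu^2\,dv$.
\end{corollary}

\begin{proof}
By Proposition~\ref{ptwise} there is a constant $L$ such that $V\le\ell/4$ where $\sqrt\ell\,d_x\ge L$. Take $\psi=(e^{\sqrt\ell\,d_x/2}-e^{L/2})_+$ in \eqref{IMS}. We have
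\[
V\psi^2\le\frac\ell4\psi^2,\qquad|\nabla_H\psi|^2\le\frac\ell2\psi^2+\frac\ell2e^L .
\]
It follows that $\int\psi^2u^2\,dv\le2e^L\int u^2\,dv$, which implies the claim.
\end{proof}

The second consequence controls derivatives in all directions.

\begin{corollary}\label{deriv}
In the chart $\Omega_{2r_0}$ centered at $x$,
\[
\sum_I\rho^{|I|}|Z_Iu|\le C\big(1+\sqrt\ell\,d_x\big)^{2s}u .
\]
\end{corollary}

\begin{proof}
Fix $y\ne x$ and let $\sigma=\min\{d_x(y),\ell^{-1/2}\}$. By Proposition~\ref{ptwise}, $\ell+V\le C\sigma^{-2}$ on $B(y,\sigma/2)$. The Harnack inequality in (P4) shows that $u/u(y)$ lies between two positive constants on $B(y,\sigma/4)$. Choose $t=c\sigma$ so that $\Psi_y(\Omega_{2t})\subset B(y,\sigma/4)$. Then $f=u\circ\Psi_y\circ\delta_t/u(y)$ satisfies
\[
c\le f\le C,\qquad\Delta^{y,t}f=\Gamma(f):=t^2\ell f-t^2V(y)f^{r-1}\quad\text{in }\Omega_2 .
\]
Each derivative of $\Gamma$ is uniformly bounded on $[c,C]$. The composition estimate for bounded functions \cite[Chapter~13]{Ta} therefore gives
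\[
\|\chi\Gamma(f)\|_{H^\alpha}\le C_{\alpha,\chi,\chi'}(1+\|\chi'f\|_{H^\alpha}),\qquad\alpha\ge0,
\]
for cutoffs as in (P5). Starting from $\alpha=0$ and applying (P5) finitely many times on shrinking domains, we obtain $\|f\|_{C^2(\Omega_1)}\le C$. By (P2), this implies
\[
|Z_Iu(y)|\le C\sigma^{-|I|}u(y).
\]
A change of adapted frame replaces $Z_i$ by a smooth combination of fields of weight at most $n_i$. Since $\sigma\le1$, the bound also holds for the frame used at $x$. Finally, $\rho\le Cd_x$, $d_x(y)/\sigma\le1+\sqrt\ell\,d_x(y)$ and $|I|\le2s$.
\end{proof}

\section{The proof of Theorem~\ref{thm1}}\label{s5}

Fix $\eta\in C_c^\infty(\Omega_{2r_0})$ with $0\le\eta\le1$ and $\eta=1$ on $\Omega_{r_0}$. The next lemma is the counterpart of the localized energy estimate in \cite{TZ}.

\begin{lemma}\label{local}
There is $\ell_0$ with the following property. If $\ell\ge\ell_0$ and $\lambda_\ell<\gamma\le S$, then there are $x\in M$ and a nonnegative $w\in C_c^\infty(\Omega_{2r_0})$ such that, with $\varepsilon=\|w\|_2$,
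\begin{gather}
\int w^q\,dv_x=1,\qquad\rho^2w^{q-2}\le C,\qquad\cN(w)\le C\varepsilon,\qquad0<\varepsilon\le C\ell^{-1/2},\label{w1}\\
|\cA_x(w)|+\Big|\int bw^q\,dv_x\Big|\le C\varepsilon,\label{w2}\\
\int|\hn w|^2\,dv_x-\gamma+\cA_x(w)-\frac{2\gamma}q\int bw^q\,dv_x+\frac\ell2\varepsilon^2\le C\varepsilon^2 .\label{w3}
\end{gather}
\end{lemma}

\begin{proof}
Let $u$ and $x$ be as in Section~\ref{s3}, and first put $w=\eta u$. Corollary~\ref{agmon} gives $\|u\|_2^2\le2\|w\|_2^2$ for large $\ell$. By Corollaries~\ref{agmon} and~\ref{deriv} and by \eqref{equiv},
\[
\cN(w)\le C\|u\|_2\le C\|w\|_2 .
\]
The support of $w$ has volume at most one. Hence H\"older's inequality gives
\[
\int_M\eta^2u^r\,dv\le\|w\|_r^2\,\|u\|_r^{r-2}\le\|w\|_q^2 .
\]
We use \eqref{IMS} with $\psi=\eta$. For large $\ell$ the term $\int|\nabla_H\eta|^2u^2\,dv$ is at most $\frac\ell2\|w\|_2^2$, so
\begin{equation}\label{below}
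\|\nabla_Hw\|_2^2+\frac\ell2\|w\|_2^2\le\gamma\|w\|_q^2 .
\end{equation}
By \eqref{core} we have $c\le\|w\|_r\le\|w\|_q\le C$. We may thus multiply $w$ by a constant between $c$ and $C$ to arrange $\int w^qdv_x=1$. Now \eqref{w1} follows from Proposition~\ref{ptwise} and \eqref{below}. In particular,
\begin{equation}\label{moment}
\int\rho^2w^q\,dv_x\le C\varepsilon^2 .
\end{equation}

By Lemma~\ref{expand} and \eqref{below}, the number $X=\|\hn w\|_{L^2(G_x)}$ satisfies $X^2\le C+C\varepsilon X$. So $X\le C$ and $|\cA_x(w)|\le C\varepsilon$. The other half of \eqref{w2} follows from \eqref{moment} and the Cauchy--Schwarz inequality. Finally, Lemma~\ref{expand}, \eqref{moment} and concavity of the power $2/q$ give
\[
\|w\|_q^2\le1+\frac2q\int bw^q\,dv_x+C\varepsilon^2 .
\]
Inserting this and the expansion of $\|\nabla_Hw\|_2^2$ in \eqref{below} yields \eqref{w3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
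Suppose that $\ell\ge\ell_0$ and $\lambda_\ell<\gamma\le S$, and take $x,w$ from Lemma~\ref{local}. The sharp inequality \eqref{model} on $G_x$ gives $\int|\hn w|^2dv_x\ge K(x)^{-2}\ge S$. By \eqref{w2} and \eqref{w3},
\[
S-\gamma\le C\varepsilon-\frac\ell2\varepsilon^2\le\frac{C}{\ell}.
\]
Letting $\gamma$ decrease to $\lambda_\ell$, we find that $\lambda_\ell\ge S-C/\ell$. This bound is trivial if $\lambda_\ell\ge S$. Thus, for all $\ell\ge\ell_0$ and all $u\in S^{1,2}(M)$,
\[
S\|u\|_q^2\le\|\nabla_Hu\|_2^2+\ell\|u\|_2^2+\frac C\ell\|u\|_q^2 .
\]
For $u\ne0$ choose $\ell=\ell_0+\|u\|_q/\|u\|_2$. Since $\|u\|_2\le C\|u\|_q$, we obtain
\begin{equation}\label{mixed}
S\|u\|_q^2\le\|\nabla_Hu\|_2^2+C\|u\|_2\|u\|_q .
\end{equation}
For nonnegative numbers, $X^2\le\alpha^2+\beta X$ implies $X\le\alpha+\beta$. Hence $\|u\|_q\le K\|\nabla_Hu\|_2+CK^2\|u\|_2$. The optimality of $K$ was shown in Section~\ref{s2}.
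\end{proof}

\section{The proof of Theorem~\ref{thm2}}\label{s6}

Let $M$ be of Heisenberg type with $N>3$, and put $k=N-m$. Since $m$ is even and $m=2$ forces $k=1$, we have $m\ge4$ and $Q=m+2k\ge6$. For $\theta\in(T_xM/H_x)^*$ define $J_\theta$ by $g(J_\theta z,z')=\theta([z,z'])$. The relation $J_\theta^2=-|\theta|^2\,\mathrm{Id}$ defines a smooth metric on $TM/H$. We choose the adapted frames so that $Z_{m+1},\dots,Z_N$ project to orthonormal frames of $TM/H$. Then each $G_x$ has the form described in Appendix~\ref{app}.

Let $v^0$ be the volume with $v^0(Z_1,\dots,Z_N)=1$. For this volume $dv_x=d\xi$, and by Proposition~\ref{stab} the constant $K(x)=K_0$ does not depend on $x$.

It suffices to prove the theorem for $v=v^0$. Indeed, let $v=hv^0$ and $h_0=\min h$. Then $K(x)=h(x)^{-1/Q}K_0$, so $K=h_0^{-1/Q}K_0$. Apply the inequality for $v^0$ to $h^{1/2}u$, and use
\[
\|h^{1/2}u\|_{L^q(v^0)}^2\ge h_0^{2/Q}\|u\|_q^2,\qquad
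\int_M|\nabla_H(h^{1/2}u)|^2\,dv^0\le\|\nabla_Hu\|_2^2+C\|u\|_2^2 .
\]
The second bound is an integration by parts. From now on $v=v^0$.

Let $W$ be the function $U$ of the appendix, normalized in $L^q(G_x)$, and put
\[
W_{\zeta,\mu}(\xi)=\mu^{-(Q-2)/2}W\big(\delta_{1/\mu}(\zeta^{-1}\xi)\big),\qquad\zeta\in G_x,\ \mu>0 .
\]
The explicit formula for $U$ shows that
\begin{equation}\label{decay}
W\circ\delta_{-1}=W,\qquad|\hZ_IW|\le C(1+\rho)^{2-Q-|I|}.
\end{equation}
Since $Q>4$, it follows that $\cN(W_{\zeta,\mu})<\infty$. The error of order one in \eqref{w3}, for $\gamma=S$, is
\[
\cB_x(f)=\cA_x(f)-\frac{2S}q\int b|f|^q\,d\xi .
\]

\begin{lemma}\label{vanish}
We have $\cB_x(W_{\zeta,\mu})=0$ for all $x$, $\zeta$ and $\mu$.
\end{lemma}

\begin{proof}
Fix $x$ and set $P(\zeta)=\cB_x(W_{\zeta,1})$. By scaling, $\cB_x(W_{\delta_t\zeta,t})=tP(\zeta)$. So it is enough to show that $P=0$.

Substitute $\xi\mapsto\zeta\xi$ in the integrals defining $P(\zeta)$. The fields $\hZ_i$ are left invariant, so $\zeta$ appears only in $p_{ji}(\zeta\xi)$ and $b(\zeta\xi)$. These are polynomials in $\zeta$ whose coefficients are polynomials in $\xi$ of weighted degree at most $n_i$ and $1$, respectively. The resulting integrals converge by \eqref{decay}. Thus $P$ is a polynomial.

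The automorphism $\delta_{-1}$ changes the signs of $b$ and of $\hZ_1,\dots,\hZ_m$, and it preserves each $Y_j$. Hence $\cB_x(f\circ\delta_{-1})=-\cB_x(f)$. Since $W$ is invariant under $\delta_{-1}$,
\begin{equation}\label{odd}
P(\delta_{-1}\zeta)=-P(\zeta).
\end{equation}

Now fix $\zeta$, and test \eqref{mixed} with $f_t=\eta W_{\delta_t\zeta,t}$ as $t\to0$. By \eqref{decay}, the cutoff changes each of the main terms in Lemma~\ref{expand} by $O(t^{Q-2})$. Also $\cN(f_t)=O(t)$ and $\int\rho^2f_t^q\,d\xi=O(t^2)$. Therefore
\[
\|\nabla_Hf_t\|_2^2-S\|f_t\|_q^2=tP(\zeta)+O(t^2),\qquad\|f_t\|_q\to1,
\]
where the error terms may depend on $\zeta$. On the other hand,
\[
\|f_t\|_2\le C\|W_{\delta_t\zeta,t}\|_{L^2(G_x)}=Ct\|W\|_{L^2(G_x)}
\]
with $C$ independent of $\zeta$. Dividing \eqref{mixed} by $t$ and letting $t\to0$, we get $P(\zeta)\ge-C$ for every $\zeta$. By \eqref{odd}, the polynomial $P$ is bounded. It is therefore constant, and \eqref{odd} shows that the constant is zero.
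\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We must show that $\lambda_\ell\ge S$ for some $\ell$. Suppose not. For large $\ell$ take $x,w,\varepsilon$ from Lemma~\ref{local} with $\gamma=S$, and put $\cD=\int|\hn w|^2d\xi-S\ge0$. In this proof all norms are taken on $G_x$. Inequality \eqref{w3} reads
\begin{equation}\label{final}
\cD+\cB_x(w)+\frac\ell2\varepsilon^2\le C\varepsilon^2 .
\end{equation}
By \eqref{w1} and \eqref{w2}, $\cD\le C\varepsilon\le C\ell^{-1/2}$. Since $w\ge0$ and $\|w\|_{L^q}=1$, Proposition~\ref{stab} provides a function $\widetilde W=W_{\zeta,\mu}$ with
\begin{equation}\label{close}
\|\hn(w-\widetilde W)\|_{L^2}+\|w-\widetilde W\|_{L^q}\le C\cD^{1/2}.
\end{equation}
Here the multiple of $\widetilde W$ given by that proposition is $1+O(\cD^{1/2})$, and we have replaced it by $1$.

We first locate $\widetilde W$. The set $\zeta\Omega_\mu$ has measure $2^N\mu^Q$, and $\widetilde W\ge c\mu^{-(Q-2)/2}$ on it. Since $\cD$ is small, \eqref{close} and Chebyshev's inequality show that $w\ge\frac c2\mu^{-(Q-2)/2}$ on at least half of this set. Integrating $w^2$ there gives $\mu\le C\varepsilon$. At any point $\xi$ of that half, the bound $\rho^2w^{q-2}\le C$ gives $\rho(\xi)\le C\mu$. Hence $\rho(\zeta)\le C\mu$. By \eqref{decay} and scaling,
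\begin{equation}\label{Wnorm}
\cN(\widetilde W)^2+\int\rho^2\widetilde W^q\,d\xi\le C\mu^2\le C\varepsilon^2 .
\end{equation}

Next we compare $\cB_x(w)$ with $\cB_x(\widetilde W)$. With $f=w-\widetilde W$ and $h=w+\widetilde W$,
\[
\cA_x(w)-\cA_x(\widetilde W)=\int\Big(\sum_{j\le m}\hZ_jf\,Y_jh+b\,\hn f\cdot\hn h\Big)d\xi+\sum_{j\le m}\int Y_jf\,\hZ_jh\,d\xi .
\]
The first integral is bounded by $C\|\hn f\|_{L^2}\cN(h)$. The remaining ones contain non-horizontal derivatives of $f$, which \eqref{close} does not control, so we integrate by parts. The divergence $\dv Y_j=\sum_i\hZ_ip_{ji}$ is a constant, and there is no contribution from infinity by \eqref{decay}. Using the Hardy inequality $\|f/\rho\|_{L^2}\le C\|\hn f\|_{L^2}$ \cite{CCR}, we get
\[
\Big|\int Y_jf\,\hZ_jh\,d\xi\Big|\le\|f/\rho\|_{L^2}\big\|\rho\big(Y_j\hZ_jh+(\dv Y_j)\hZ_jh\big)\big\|_{L^2}\le C\|\hn f\|_{L^2}\cN(h).
\]
By \eqref{w1} and \eqref{Wnorm}, $\cN(h)\le C\varepsilon$.

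Let $q'=q/(q-1)<2$. Since $w^q$ and $\widetilde W^q$ are probability densities, H\"older's inequality, \eqref{moment} and \eqref{Wnorm} give
\[
\Big|\int b\,(w^q-\widetilde W^q)\,d\xi\Big|\le C\|f\|_{L^q}\Big(\int\rho^{q'}(w^q+\widetilde W^q)\,d\xi\Big)^{1/q'}\le C\varepsilon\|f\|_{L^q}.
\]
Combining these estimates with \eqref{close} and Lemma~\ref{vanish}, we obtain
\[
|\cB_x(w)|\le C\varepsilon\cD^{1/2}\le\cD+C\varepsilon^2 .
\]
Now \eqref{final} gives $\ell\varepsilon^2\le C\varepsilon^2$. Since $\varepsilon>0$, this is false for large $\ell$, and Theorem~\ref{thm2} is proved.
\end{proof}

\appendix
\section{The stability estimate on groups of Heisenberg type}\label{app}

Let $J_1,\dots,J_k$ be skew-symmetric $m\times m$ matrices such that $J_\tau=\sum_l\tau_lJ_l$ satisfies $J_\tau^2=-|\tau|^2\,\mathrm{Id}$. The corresponding group of Heisenberg type is $G=\R^m\times\R^k$, with
\[
(z,\tau)(z',\tau')=\Big(z+z',\ \big(\tau_l+\tau_l'+\tfrac12J_lz\cdot z'\big)_l\Big).
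\]
Its left-invariant and right-invariant horizontal fields are
\[
X_j=\partial_{z_j}+\tfrac12\sum_l(J_lz)_j\partial_{\tau_l},\qquad\widetilde X_j=\partial_{z_j}-\tfrac12\sum_l(J_lz)_j\partial_{\tau_l}.
\]
In this appendix $\nabla=(X_1,\dots,X_m)$, $\Delta=\sum X_j^2$, and norms refer to Lebesgue measure. Let $\mathring S$ be the completion of $C_c^\infty(G)$ for $\|\nabla f\|_2$, and let $K_0$ be the sharp Sobolev constant. Set
\[
a=1+\frac{|z|^2}4,\qquad F=a^2+|\tau|^2,\qquad\beta=\frac{Q-2}4,\qquad U=F^{-\beta},\qquad\Lambda=m\beta .
\]
Define $U_{\zeta,\mu}$ in the same way as $W_{\zeta,\mu}$.

\begin{proposition}\label{stab}
We have $K_0^{-2}=\Lambda\|U\|_q^{q-2}$, which depends only on $(m,k)$. There is $C=C(m,k)$ such that for every $f\in\mathring S$ one can find $\kappa\in\R$, $\zeta\in G$ and $\mu>0$ with
\[
\|\nabla(f-\kappa U_{\zeta,\mu})\|_2^2\le C\big(\|\nabla f\|_2^2-K_0^{-2}\|f\|_q^2\big).
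\]
\end{proposition}

The value of $K_0$ is due to Yang \cite{Yang}, and the estimate on the Heisenberg group is due to Loiudice \cite{Lo}. We know no reference for the estimate on a general group of Heisenberg type, so we give a proof. Step 2 is the argument of Frank--Lieb \cite{FL}, which Yang carried over to these groups. Step 4 is the argument of Bianchi--Egnell \cite{BE}. We use the following theorem \cite{GV,V}: every normalized minimizing sequence for the Sobolev quotient on a Carnot group has, after translations and dilations, a subsequence converging in $\mathring S$.

\begin{proof}
For given $(m,k)$ there are finitely many systems $(J_l)$ up to orthogonal equivalence, since they are Clifford modules. So we may fix $G$.

\medskip\noindent\emph{Step 1: identities.}
Direct computation gives
\[
\nabla F=az+J_\tau z,\qquad|\nabla F|^2=|z|^2F,\qquad\Delta F=m+(\beta+1)|z|^2 .
\]
Hence $-\Delta U=\Lambda U^{q-1}$. Note also that $U^{q-2}=F^{-1}$ and $(q-2)\Lambda=m$.

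Let $E=z\cdot\partial_z+2\tau\cdot\partial_\tau$. The operators
\[
A_0=\tfrac12E+\beta,\qquad A_j=\widetilde X_j\ \ (1\le j\le m),\qquad A_{m+l}=\partial_{\tau_l}\ \ (1\le l\le k)
\]
generate the action $f\mapsto f_{\zeta,\mu}$ of dilations and left translations. They satisfy $A_\alpha U=-\beta\omega_\alpha U$, where
\[
\omega_0=1-\frac{2a}F,\qquad\omega_j=\frac{(az-J_\tau z)_j}F,\qquad\omega_{m+l}=\frac{2\tau_l}F .
\]
Using $|z|^2=4a-4$ and $J_lz\cdot J_\tau z=\tau_l|z|^2$, one checks that
\begin{equation}\label{ids}
\sum_\alpha\omega_\alpha^2=1,\qquad EF=2(1+\omega_0)F,\qquad\sum_\alpha\omega_\alpha A_\alpha=\tfrac12E-F^{-1}J_\tau z\cdot\partial_z+\beta\omega_0 .
\end{equation}

On $\mathring S$ define
\[
\langle f,h\rangle=\int F^{-1}fh,\qquad\cQ(f,h)=\int\nabla f\cdot\nabla h-(q-1)\Lambda\langle f,h\rangle,
\]
and write $\cQ(f)=\cQ(f,f)$. The form $\langle\cdot,\cdot\rangle$ is compact, because $F^{-1}\in L^{Q/2}$. We have $\cQ(U,\cdot)=-m\langle U,\cdot\rangle$.

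Differentiating the equation for $U_{\zeta,\mu}$ in the parameters shows that $\omega_\alpha U$ lies in the kernel of $\cQ$. Equivalently, $-\sum_jX_j(U^2X_j\omega_\alpha)=mF^{-1}U^2\omega_\alpha$. Multiply this by $\omega_\alpha$, sum, and use $\sum\omega_\alpha^2=1$. We find $\sum|\nabla\omega_\alpha|^2=mF^{-1}$, and therefore
\begin{equation}\label{sum}
\sum_\alpha\|\nabla(\omega_\alpha f)\|_2^2=\|\nabla f\|_2^2+m\langle f,f\rangle,\qquad f\in\mathring S .
\end{equation}

\medskip\noindent\emph{Step 2: the extremals are the multiples of the $U_{\zeta,\mu}$.}
Let $f$ be an extremal with $\|f\|_q=1$, and set
\[
\Phi(\zeta,\mu)=\int|f|^q\log\frac{U_{\zeta,\mu}}U,\qquad L=\frac{(1+\mu+\rho(\zeta))^2}\mu .
\]
The quantity $(U_{\zeta,\mu}/U)^{2/(Q-2)}$ is comparable to
\[
\frac{\mu(1+\rho(\xi))^2}{(\mu+\rho(\zeta^{-1}\xi))^2}.
\]
It is at most $CL$ everywhere. It is at most $C_R/L$ on the set where $\rho(\xi)\le R$ and $\rho(\zeta^{-1}\xi)\ge1/R$. For $R$ large, this set carries at least three quarters of the mass of $|f|^q$, whatever $\zeta$ is. Thus $\Phi\le C_f-c\log L$, and the continuous function $\Phi$ has a maximum. After translating and dilating $f$, we may assume that the maximum is at $(0,1)$. Differentiating there gives $\int\omega_\alpha|f|^q=0$ for all $\alpha$.

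The second variation of the Sobolev quotient at $f$ gives
\begin{equation}\label{second}
\|\nabla\phi\|_2^2\ge(q-1)K_0^{-2}\int|f|^{q-2}\phi^2\qquad\text{whenever }\int|f|^{q-2}f\phi=0 .
\end{equation}
Take $\phi=\omega_\alpha f$ and sum over $\alpha$. By \eqref{sum} and $K_0^{-2}=\|\nabla f\|_2^2$, we get $\|\nabla f\|_2^2\le\Lambda\langle f,f\rangle$. But the equation for $U$ gives
\[
\|\nabla f\|_2^2-\Lambda\langle f,f\rangle=\int U^2|\nabla(f/U)|^2 .
\]
Hence $f$ is a multiple of $U$. Since extremals exist, this proves the claim and the formula for $K_0$. In addition, \eqref{second} now says that $\cQ(\phi)\ge0$ whenever $\langle\phi,U\rangle=0$.

\medskip\noindent\emph{Step 3: the kernel of $\cQ$ is spanned by the $\omega_\alpha U$.}
Let $\phi$ lie in the kernel, with $\langle\phi,\omega_\alpha U\rangle=0$ for all $\alpha$. By hypoellipticity, $\phi$ is smooth. Put $h_\alpha=\omega_\alpha\phi$ and $g_\alpha=-\beta^{-1}A_\alpha\phi$. We claim that $g_\alpha\in\mathring S$ and
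\begin{equation}\label{galpha}
\cQ(g_\alpha,\cdot)=(q-1)m\langle h_\alpha,\cdot\rangle .
\end{equation}

To see this, let $\phi_t$ and $U_t$ be the images of $\phi$ and $U$ under the one-parameter group generated by $A_\alpha$. Then $-\Delta\phi_t=(q-1)\Lambda U_t^{q-2}\phi_t$, so
\[
\cQ\Big(\frac{\phi_t-\phi}t,h\Big)=(q-1)\Lambda\int\frac{U_t^{q-2}-U^{q-2}}t\,\phi_th,\qquad h\in\mathring S .
\]
As $t\to0$, the quotient on the right tends to $-\omega_\alpha F^{-1}$ in $L^{Q/2}$, and $\phi_t\to\phi$ in $L^q$. The operator defined by $\cQ$ is a compact perturbation of the identity. So the component of $(\phi_t-\phi)/t$ orthogonal to the kernel converges in $\mathring S$. Also $(\phi_t-\phi)/t\to A_\alpha\phi$ locally uniformly, so the component in the finite-dimensional kernel converges too. This proves the claim.

We have $\langle h_\alpha,U\rangle=0$. Testing \eqref{galpha} with $U$ gives $\langle g_\alpha,U\rangle=0$, and testing it with $\phi$ gives $\langle\omega_\alpha\phi,\phi\rangle=0$.

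The field $F^{-2}J_\tau z\cdot\partial_z$ is divergence free, and \eqref{ids} gives $\dv(F^{-1}E)=(4\beta-2\omega_0)F^{-1}$. We now integrate by parts using the last identity in \eqref{ids}. This is justified by cutoffs of the form $\chi(F/R)$, since $F^{-1}\phi^2$ is integrable. The result is
\[
-\beta\sum_\alpha\langle h_\alpha,g_\alpha\rangle=\int F^{-1}\phi\sum_\alpha\omega_\alpha A_\alpha\phi=-\beta\langle\phi,\phi\rangle+\big(\beta+\tfrac12\big)\langle\omega_0\phi,\phi\rangle=-\beta\langle\phi,\phi\rangle .
\]
Together with \eqref{galpha} and \eqref{sum}, this yields
\[
\sum_\alpha\cQ(g_\alpha)=\sum_\alpha\cQ(g_\alpha,h_\alpha)=(q-1)m\langle\phi,\phi\rangle,\qquad\sum_\alpha\cQ(h_\alpha)=m\langle\phi,\phi\rangle .
\]
Since $\langle g_\alpha-h_\alpha,U\rangle=0$, Step 2 gives
\[
0\le\sum_\alpha\cQ(g_\alpha-h_\alpha)=-(q-2)m\langle\phi,\phi\rangle .
\]
Thus $\phi=0$.

\medskip\noindent\emph{Step 4: conclusion.}
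By Steps 2 and 3 and the compactness of $\langle\cdot,\cdot\rangle$, we have $\cQ(\phi)\ge c\|\nabla\phi\|_2^2$ for all $\phi$ orthogonal to $U$ and to the $\omega_\alpha U$. These functions are eigenfunctions, so orthogonality to them has the same meaning in $\mathring S$ and for $\langle\cdot,\cdot\rangle$.

The distance from any $f$ to the set of extremals is attained, because $U_{\zeta,\mu}$ tends weakly to zero when $(\zeta,\mu)$ leaves every compact set. Suppose that the stated estimate fails. Then there are $f_j$ with $\|\nabla f_j\|_2=1$ whose deficit, divided by the squared distance to the extremals, tends to zero. The distance is at most one, so $(f_j)$ is a minimizing sequence. By the compactness theorem quoted above and Step 2, the distance tends to zero.

After a translation, a dilation and multiplication by a constant, we may write $f_j=U+\phi_j$, where $U$ is a nearest extremal. Then $\phi_j\to0$ in $\mathring S$, and $\phi_j$ is orthogonal to $U$ and to the $\omega_\alpha U$. Taylor's formula gives
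\[
\|\nabla f_j\|_2^2-K_0^{-2}\|f_j\|_q^2=\cQ(\phi_j)+o(\|\nabla\phi_j\|_2^2)\ge\frac c2\|\nabla\phi_j\|_2^2
\]
for large $j$. This contradicts the choice of $f_j$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{A} T. Aubin, Probl\`emes isop\'erim\'etriques et espaces de Sobolev, J. Differential Geom. 11 (1976).

\bibitem{AL} T. Aubin, Y. Y. Li, On the best Sobolev inequality, J. Math. Pures Appl. 78 (1999).

\bibitem{BGRV} F. Baudoin, E. Grong, L. Rizzi, S. Vega-Molino, H-type foliations, Differential Geom. Appl. 85 (2022).

\bibitem{Be} A. Bella\"iche, The tangent space in sub-Riemannian geometry, in Sub-Riemannian Geometry, Progr. Math. 144, Birkh\"auser, 1996.

\bibitem{BE} G. Bianchi, H. Egnell, A note on the Sobolev inequality, J. Funct. Anal. 100 (1991).

\bibitem{CDG} L. Capogna, D. Danielli, N. Garofalo, An embedding theorem and the Harnack inequality for nonlinear subelliptic equations, Comm. Partial Differential Equations 18 (1993).

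\bibitem{CP} W. Choi, R. Ponge, Privileged coordinates and nilpotent approximation for Carnot manifolds, II. Carnot coordinates, J. Dyn. Control Syst. 25 (2019).

\bibitem{CCR} P. Ciatti, M. Cowling, F. Ricci, Hardy and uncertainty inequalities on stratified Lie groups, Adv. Math. 277 (2015).

\bibitem{CGL} G. Citti, N. Garofalo, E. Lanconelli, Harnack's inequality for sum of squares of vector fields plus a potential, Amer. J. Math. 115 (1993).

\bibitem{CHT} Y. Colin de Verdi\`ere, L. Hillairet, E. Tr\'elat, Small-time asymptotics of hypoelliptic heat kernels near the diagonal, nilpotentization and related results, Ann. H. Lebesgue 4 (2021).

\bibitem{D} O. Druet, The best constants problem in Sobolev inequalities, Math. Ann. 314 (1999).

\bibitem{DH} O. Druet, E. Hebey, The $AB$ program in geometric analysis: sharp Sobolev inequalities and related problems, Mem. Amer. Math. Soc. 160 (2002).

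\bibitem{F} G. B. Folland, Subelliptic estimates and function spaces on nilpotent Lie groups, Ark. Mat. 13 (1975).

\bibitem{FH} R. L. Frank, B. Helffer, On Courant and Pleijel theorems for sub-Riemannian Laplacians, arXiv preprint (2024).

\bibitem{FJWX} R. L. Frank, T. Jin, H.-Y. Wang, J. Xiong, Sharp Sobolev inequalities under first moment constraints, arXiv:2610.20001.

\bibitem{FL} R. L. Frank, E. H. Lieb, Sharp constants in several inequalities on the Heisenberg group, Ann. of Math. 176 (2012).

\bibitem{GN96} N. Garofalo, D.-M. Nhieu, Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces, Comm. Pure Appl. Math. 49 (1996).

\bibitem{GN} N. Garofalo, D.-M. Nhieu, Lipschitz continuity, global smooth approximations and extension theorems for Sobolev functions in Carnot--Carath\'eodory spaces, J. Anal. Math. 74 (1998).

\bibitem{GV} N. Garofalo, D. Vassilev, Regularity near the characteristic set in the non-linear Dirichlet problem and conformal geometry of sub-Laplacians on Carnot groups, Math. Ann. 318 (2000).

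\bibitem{H} E. Hebey, Nonlinear Analysis on Manifolds: Sobolev Spaces and Inequalities, Courant Lecture Notes 5, 1999.

\bibitem{HV} E. Hebey, M. Vaugon, Meilleures constantes dans le th\'eor\`eme d'inclusion de Sobolev, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 13 (1996).

\bibitem{Ho} L. H\"ormander, Hypoelliptic second order differential equations, Acta Math. 119 (1967).

\bibitem{IMV} S. Ivanov, I. Minchev, D. Vassilev, The optimal constant in the $L^2$ Folland--Stein inequality on the quaternionic Heisenberg group, Ann. Sc. Norm. Super. Pisa Cl. Sci. 11 (2012).

\bibitem{JL88} D. Jerison, J. M. Lee, Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem, J. Amer. Math. Soc. 1 (1988).

\bibitem{JL89} D. Jerison, J. M. Lee, Intrinsic CR normal coordinates and the CR Yamabe problem, J. Differential Geom. 29 (1989).

\bibitem{LR} Y. Y. Li, T. Ricciardi, A sharp Sobolev inequality on Riemannian manifolds, arXiv:math/0201232.

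\bibitem{Lo} A. Loiudice, Improved Sobolev inequalities on the Heisenberg group, Nonlinear Anal. 62 (2005).

\bibitem{MNQ} C. Morpurgo, S. Nardulli, L. Qin, Sharp Sobolev inequalities on noncompact Riemannian manifolds with bounded Ricci curvature, arXiv:2602.06648.

\bibitem{NSW} A. Nagel, E. M. Stein, S. Wainger, Balls and metrics defined by vector fields I: Basic properties, Acta Math. 155 (1985).

\bibitem{RS} L. P. Rothschild, E. M. Stein, Hypoelliptic differential operators and nilpotent groups, Acta Math. 137 (1976).

\bibitem{T} G. Talenti, Best constant in Sobolev inequality, Ann. Mat. Pura Appl. 110 (1976).

\bibitem{TZ} Z. Tang, B. Zhang, A sharp Sobolev inequality on compact CR manifolds, arXiv:2609.09841.

\bibitem{Ta} M. E. Taylor, Partial Differential Equations III: Nonlinear Equations, Springer, 1996.

\bibitem{V} D. Vassilev, Existence of solutions and regularity near the characteristic boundary for sub-Laplacian equations on Carnot groups, Pacific J. Math. 227 (2006).

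\bibitem{W} W. Wang, The Yamabe problem on quaternionic contact manifolds, Ann. Mat. Pura Appl. 186 (2007).

\bibitem{WW} F. Wu, W. Wang, On the Yamabe problem on contact Riemannian manifolds, Ann. Global Anal. Geom. 56 (2019).

\bibitem{Yan} Z. Yan, Improved higher-order Sobolev inequalities on CR sphere, J. Funct. Anal. 284 (2023).

\bibitem{Yang} Q. Yang, The optimal constant in the $L^2$ Folland--Stein inequality on the H-type group, J. Funct. Anal. 286 (2024).

\end{thebibliography}

\end{document}
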